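\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\ba}{\mathbf a}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\cp}{\operatorname{cap}}

\begin{document}
\title{Wiener's Criterion for Parabolic Systems\\ of $p$-Laplacian Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Wiener's criterion for vector-valued solutions of parabolic systems
of $p$-laplacian type, for $\frac{2N}{N+1}<p<\frac{2N}{N-1}$, $p\ne2$. In a
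cylinder with arbitrary cross section, solutions of systems with measurable
coefficients attain their boundary values at a rate given by the Wiener
integral, with the optimal exponent $\frac1{p-1}$. In an arbitrary bounded
open set of space-time, a boundary point is regular for the $p$-Laplace system
if and only if it is regular for the scalar equation. The proof estimates the
decay of the mean width of the convex hull of the range of the solution.
\end{abstract}

\section{Introduction}
Let $N\ge2$ and $m\ge1$. We study the boundary behaviour of solutions
$u=(u^1,\dots,u^m)$ of the system
\begin{equation}\label{sys}
u^\alpha_t-\dvg\big(|Du|^{p-2}\,\ba(x,t,u,Du)\,Du^\alpha\big)=0,
\qquad\alpha=1,\dots,m.
\end{equation}
Here $|Du|$ is the Euclidean norm of the full spatial gradient, and $\ba$ is a
Borel measurable $N\times N$ matrix such that
\begin{equation}\label{struct}
\ba\xi\cdot\xi\ge C_o|\xi|^2,\qquad|\ba\xi|\le C_1|\xi|
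\qquad\text{for all }\xi\in\R^N,
\end{equation}
with $C_o,C_1>0$. The \emph{prototype} $\ba=I$ is the parabolic $p$-Laplace
system. Throughout the paper,
\begin{equation}\label{range}
\frac{2N}{N+1}<p<\frac{2N}{N-1},\quad p\ne2;\qquad\text{that is,}\qquad
0<\vartheta:=\frac{N|p-2|}{p}<1 .
\end{equation}
The numbers $\{p,N,m,C_o,C_1\}$ are the \emph{data}. Unless we say otherwise,
$c$ and $C$ are positive constants depending only on the data. Suprema and
limits of solutions are essential ones.

We begin with cylinders. For a bounded open set $E\subset\R^N$ write
$E_T=E\times(0,T]$ and $S_T=\partial E\times(0,T]$. Let
$g\in C(\overline{E_T};\R^m)\cap L^p(0,T;W^{1,p}(E;\R^m))$. A \emph{solution
with lateral datum $g$} is a map
\[
u\in C\big((0,T];L^2(E;\R^m)\big)\cap L^p\big(0,T;W^{1,p}(E;\R^m)\big)
\]
which satisfies \eqref{sys} in the sense of distributions, and for which
$(u-g)(\cdot,t)\in W^{1,p}_o(E;\R^m)$ for a.e.\ $t$. Given $(x_o,t_o)\in S_T$,
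put
\begin{gather*}
\delta(\rho)=\frac{\cp_p(\overline B_\rho(x_o)\setminus E,B_{2\rho}(x_o))}
{\cp_p(\overline B_\rho(x_o),B_{2\rho}(x_o))},\\
Q_\rho(\omega)=B_{8\rho}(x_o)\times(t_o-8\omega^{2-p}\rho^p,t_o],
\end{gather*}
where $\cp_p$ is the elliptic variational capacity.

\begin{theorem}\label{T1}
Assume \eqref{struct}--\eqref{range}, and let $u$ be a solution with lateral
datum $g$. Let $R_o,\omega_o>0$ be such that $8\omega_o^{2-p}R_o^p<t_o$ and
$|u-g(x_o,t_o)|\le\omega_o$ in $Q_{R_o}(\omega_o)\cap E_T$. Then for all
$\rho\in(0,R_o)$,
\begin{equation}\label{decay}
\sup_{Q_\rho(\omega_o)\cap E_T}|u-g(x_o,t_o)|\le
2\omega_o\exp\Big\{-c\int_\rho^{R_o}[\delta(s)]^{\frac1{p-1}}\frac{ds}s\Big\}
+16\,\omega_g,
\end{equation}
where $\omega_g$ is the supremum of $|g-g(x_o,t_o)|$ over
$Q_{R_o}(\omega_o)\cap E_T$.
\end{theorem}

\begin{corollary}\label{C1}
If $\int_0^1[\delta(s)]^{\frac1{p-1}}\frac{ds}s=\infty$, then every bounded
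solution with lateral datum $g$ tends to $g(x_o,t_o)$ at $(x_o,t_o)$. For the
prototype, this holds for all $g$ only if the integral diverges.
\end{corollary}

\begin{corollary}\label{C2}
Suppose that $\delta(\rho)\ge\delta_o>0$ for all $x_o\in\partial E$ and
$\rho\le1$, as is the case for Lipschitz domains. If $g$ is H\"older
continuous, then bounded solutions of the prototype with lateral datum $g$ are
locally H\"older continuous in $\overline E\times(0,T]$.
\end{corollary}

Now let $\Omega\subset\R^{N+1}$ be any bounded open set. Perron's method is
not available for systems, so we define solutions by exhaustion, as Wiener
did. A \emph{stack} is a set $\bigcup_{i=1}^nE_i\times(t_{i-1},t_i]$ with
$E_i$ bounded and open. Let $g$ be bounded and Lipschitz on $\R^{N+1}$. A
solution in the stack with datum $g$ is a map $u$ on $\R^{N+1}$ which equals
$g$ outside the stack, is a solution with lateral datum $g$ in each slab, and
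takes there the initial value $u(\cdot,t_{i-1})$ in $L^2(E_i)$. Testing with
$(|u|-\sup|g|)_+u/|u|$ shows that $|u|\le\sup|g|$.

Let $g:\R^{N+1}\to\R^m$ be bounded and continuous. A \emph{generalized
solution} in $\Omega$ with datum $g$ is an a.e.\ limit in $\Omega$ of
solutions $u_n$ in stacks $\Omega_n\Subset\Omega$ with data $g_n$, where
$g_n\to g$ uniformly and each compact subset of $\Omega$ lies in $\Omega_n$ for
large $n$. For the prototype, generalized solutions exist and solve the system
in $\Omega$. This follows from the theory of monotone operators and the
interior estimates of \cite[Chapters VIII--IX]{DB}.

Fix $z_o=(x_o,t_o)\in\partial\Omega$. Let $\cp_a$ be the nonlinear parabolic
capacity at height $a>0$, recalled in Section~\ref{S:cap}. For $s=2^{-j}$, let
$\omega_a(j)$ be the supremum of those $q\in(0,a]$ for which the radius $r$
defined by $q^{2-p}r^p=s$ satisfies
\begin{equation}\label{test}
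\cp_a\big(F,\,B_{8Lr}(x_o)\times(t_o-5s,t_o+s)\big)>C_*\,q\,r^N,
\end{equation}
where $F=\big(\overline B_r(x_o)\times[t_o-4s,t_o-2s]\big)\setminus\Omega$. If
there is no such $q$, put $\omega_a(j)=0$. This test, with its constants $L>4$
and $C_*>0$ depending on $N$ and $p$, is due to Avelin and Parviainen
\cite{AP}.

\begin{theorem}\label{T2}
Assume \eqref{range} and fix $m\ge1$. The following are equivalent.
\begin{itemize}
\item[(i)] $\sum_j\omega_a(j)=\infty$ for every $a>0$.
\item[(ii)] The point $z_o$ is regular, in the sense of Perron, for the scalar
equation $v_t=\Delta_pv$.
\item[(iii)] For every system \eqref{sys}--\eqref{struct} and every $g$, each
generalized solution with datum $g$ tends to $g(z_o)$ at $z_o$.
\item[(iv)] The conclusion of {\rm(iii)} holds for the prototype.
\end{itemize}
\end{theorem}

The equivalence of (i) and (ii) is the scalar theorem of \cite{AP}. Our
contribution is their equivalence with (iii) and (iv).

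\subsection{Novelty and Significance}
For a single equation much is known. The elliptic criterion was completed in
\cite{KM}, and parabolic equations in cylinders were treated in \cite{KL,Sk}.
Gianazza and Liao \cite{GL}, whose paper is our starting point, obtained an
estimate of the type \eqref{decay} for $p>2$; the singular super-critical case
is in \cite{GLL}. Recently, Avelin and Parviainen \cite{AP} characterized the
regular points of $v_t=\Delta_pv$ in arbitrary bounded open sets, for
$p>\frac{2N}{N+1}$, $p\ne2$. All these results rest on a comparison principle
or on a weak Harnack inequality for scalar super-solutions.

For systems, the boundary theory has needed smooth domains \cite{CD,Bo,GWZ} or
convex ones \cite{BDLS}, and the potential estimates of \cite{KuMi} are
interior and elliptic. We know of no earlier boundary continuity theorem for
the parabolic $p$-Laplace system under a capacitary assumption.
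Corollary~\ref{C2} seems to be new already for Lipschitz domains.

The difficulty is that a component $e\cdot u$ diffuses with the coefficient
$|Du|^{p-2}$, which its own gradient does not control. We therefore treat all
directions $e$ together. Let $K$ be the convex hull of the range of $u$, and
cut from $K$ a cap of height $l$ in the direction $e$. If the cap has diameter
comparable to $l$, a concave function of $u$ behaves like a scalar
super-solution, and the capacity of the complement pushes $u$ away from the tip
of the cap. If the diameter is $Rl$ with $R$ large, De Giorgi's iteration does
the same, provided that $u$ lies in the cap on a set of density at most
$cR^{-\vartheta}$. A counting argument shows that this density is at most $C/R$
on average over the directions. Since $\vartheta<1$, the mean width of $K$
decreases in both cases. In the second case the conclusion holds only in a much
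smaller cylinder, but the decrease is large enough to pay for the scales that
are lost.

Several tools are borrowed. Convex functions of the solution are classical for
diagonal systems \cite{HW}; see \cite{Ce} for the parabolic convex hull
property. The mean width serves as a monotone quantity in \cite{MP}, and
Lemma~\ref{L:count} is in the spirit of the cap coverings of \cite{BL}.
Lemma~\ref{L:exp} adapts the expansion of positivity of \cite[Chapter 4]{DGV},
and the alternative in Proposition~\ref{P:alt} is modelled on the hot and cold
alternatives of \cite{Ku}. The capacity bounds follow ideas of \cite{GL,AKP},
and selections of scales appear in \cite{Sk,GL,AP}. From \cite{AP} we use only
the results stated in Section~\ref{S:cap}, and only for Theorem~\ref{T2}.

The range \eqref{range} contains the whole singular super-critical range in
every dimension. It is $\frac43<p<4$ for $N=2$ and $\frac32<p<3$ for $N=3$, so
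in these dimensions it contains every super-critical $p<N$ other than the
linear case $p=2$. It does not contain all $p>2$. We prove nothing for
$p\ge\frac{2N}{N-1}$, and we do not claim that this bound is optimal.

Section~\ref{S:pre} collects preliminary facts. Section~\ref{S:aux} deals with
the two kinds of caps, and Section~\ref{S:proof} contains the proofs of the
results above.

\section{Preliminaries}\label{S:pre}
Adding a zero component if necessary, we assume $m\ge2$.

\subsection{Functions of a Solution}
For $\vp\in C^2(\R^m)$ write
\[
J_\vp=|Du|^{p-2}\ba\,D[\vp(u)],\qquad
\cH_\vp=|Du|^{p-2}\sum_{\alpha,\beta}\vp_{\alpha\beta}(u)\,
\ba Du^\alpha\cdot Du^\beta,
\]
both being zero where $Du=0$. A non-negative symmetric matrix is a sum of
matrices $\xi\otimes\xi$. Hence, if $D^2\vp(u)\ge\lambda I+\mu\,\xi\otimes\xi$
with $\lambda,\mu\ge0$, then
\begin{equation}\label{hess}
\cH_\vp\ge C_o|Du|^{p-2}\big(\lambda|Du|^2+\mu|\xi^TDu|^2\big).
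\end{equation}

Let $M>0$ and $\BB=\{y\in\R^m:|y|\le M/8\}$. For a cylinder $Q$, we write
$u\in\cS_M(Q)$ if $|u|\le M$, $Du\in L^p(Q)$, the map $t\mapsto u(\cdot,t)$ is
left-continuous in $L^1$, and, for some matrix $\ba(x,t)$ satisfying
\eqref{struct},
\begin{equation}\label{class}
\partial_t\vp(u)-\dvg J_\vp+\cH_\vp\le0\quad\text{in }\mathcal D'(Q)
\end{equation}
for every non-negative $\vp\in C^2(\R^m)$ that vanishes on $\BB$. By
left-continuity, \eqref{class} can be integrated between any two times, and
bounds valid a.e.\ in a cylinder hold on each of its time slices. The
\emph{intrinsic scaling} $u\mapsto k^{-1}u(\rho x,k^{2-p}\rho^pt)$ maps $\cS_M$
to $\cS_{M/k}$.

Fix a smooth map $\pi:\R^m\to\R^m$ with $|\pi(y)|\le|y|$, which vanishes for
$|y|\le M/16$ and is the identity for $|y|\ge M/8$.

\begin{lemma}\label{L:class}
Let $u$ be a solution with datum $g$ in a stack, or in $E_T$; in the latter case
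let $Q\subset\R^N\times(0,T]$. Suppose that $|u|\le M$ and $|g|\le M/16$ in $Q$,
wherever these maps are defined. Then $\pi(u)$, extended by zero, belongs to
$\cS_M(Q)$.
\end{lemma}
\begin{proof}
Since $\pi(g)=0$ in $Q$, the map $\pi(u)$ has zero lateral values there in the
Sobolev sense. So do $\vp(u)=\vp(\pi(u))$ and $D\vp(u)$. The quantities $J_\vp$
and $\cH_\vp$ vanish where $u\in\BB$, so they are the same for $u$ and
$\pi(u)$. In a single slab, test the Steklov averaged system with
$\eta D\vp(u_h)$, where $\eta\in C_o^\infty(Q)$, and let $h\to0$. This gives
\eqref{class} with equality. At a junction time $t_i$ of a stack, $\vp(u)$ is
unchanged on $E_{i+1}$ and drops to zero elsewhere. Such a jump has the sign
required in \eqref{class}.
\end{proof}

The closed convex hull of $\BB$ and the essential range of $u$ in $Q$ is
denoted by $K(Q)$.

\subsection{Caps of a Convex Set}
Let $K\subset\R^m$ be compact and convex. For a unit vector $e$ put
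\begin{gather*}
\sigma_K(e)=\max_{y\in K}e\cdot y,\qquad h_e(y)=\sigma_K(e)-e\cdot y,\\
d(e,l)=\operatorname{diam}\{y\in K:h_e(y)\le l\}.
\end{gather*}
Sets of directions are measured by the uniform probability measure $\mathbf P$
on the sphere, and $w(K)=\int\sigma_K\,d\mathbf P$ is half the mean width of
$K$. Pick $z\in K$ with $h_e(z)=0$. Contracting $K$ towards $z$, we find
\begin{equation}\label{mono}
d(e,l)\le d(e,\lambda l)\le\lambda\,d(e,l)\qquad\text{for }\lambda\ge1 .
\end{equation}

\begin{lemma}\label{L:count}
For all $y\in K$ and $l,R>0$,
\[
\mathbf P\{e:\ h_e(y)\le l,\ d(e,l)\ge Rl\}\le C/R .
\]
\end{lemma}
\begin{proof}
The set $\Pi=\{|\xi|\le1:\ \xi\cdot(y'-y)\le l\text{ for all }y'\in K\}$ is
convex. If $e$ is one of the directions in question, then $\lambda e\in\Pi$ for
$\lambda\in[\frac12,1]$. The cap of $e$ contains a point $y'$ with
$|y'-y|\ge Rl/2$, and $e\cdot(y'-y)\ge-l$. With $n=(y'-y)/|y'-y|$ we get
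$(\lambda e+5n/R)\cdot(y'-y)>l$. Thus $\lambda e$ lies within distance $5/R$ of
the complement of $\Pi$. The points of $\Pi$ with this property have volume at
most $C/R$, because the inner parallel sets of $\Pi$ are convex subsets of the
unit ball and so have perimeter at most $C$.
\end{proof}

Suppose that $d(e,l)\le Rl$ with $R\ge1$. Write $h=h_e$, and define the smooth
concave function
\begin{equation}\label{defH}
H(y)=h(y)+\frac l2-\frac{\varrho(y)}{4R},\qquad
\varrho(y)=\sqrt{R^2l^2+|y-z|^2}.
\end{equation}

\begin{lemma}\label{L:H}
On $K$ we have $|DH|\le2$, $|D^2H|\le C/H$, and
\begin{gather}
\tfrac18(h+l)\le H\le h+\tfrac14l,\label{H1}\\
h<l\quad\text{and}\quad -D^2H\ge\frac{c}{R^2l}\,I
\qquad\text{wherever }H<l,\label{H2}\\
-D^2H+\frac{DH\otimes DH}{H}\ge\frac{c(R)}{H}\,I.\label{H3}
\end{gather}
\end{lemma}
\begin{proof}
Take $l=1$ and $z=0$. By \eqref{mono}, $h\le|y|\le R\max\{1,h\}$ on $K$. Hence
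$\max\{R,h\}\le\varrho\le\sqrt2R\max\{1,h\}$. This gives \eqref{H1}, and shows
that $H>1$ where $h\ge1$. For $\xi=\xi'+\lambda y/|y|$ with $\xi'\perp y$,
\[
-D^2H\,\xi\cdot\xi=\frac1{4R\varrho}
\Big(|\xi'|^2+\frac{R^2}{\varrho^2}\lambda^2\Big).
\]
All the assertions follow from these formulas, except \eqref{H3} where $h>1$.
There $y\cdot DH\ge h-\frac{|y|}{4R}\ge\frac{3|y|}{4R}$, so that
$|\lambda|\le CR(|\xi'|+|DH\cdot\xi|)$. Since $\varrho\le12RH$, this proves
\eqref{H3}.
\end{proof}

\subsection{De Giorgi's Iteration}
\begin{lemma}\label{L:DG}
Let $P_\rho=B_\rho\times(-\rho,0]$, $\Theta\ge1$ and $v\ge0$. Suppose that
\begin{multline*}
\sup_{-\rho'<t\le0}|\{v(\cdot,t)<k'\}\cap B_{\rho'}|
+\frac1\Theta\iint_{\{v<k'\}\cap P_{\rho'}}|Dv|^p\\
\le\frac{\Gamma\,|\{v<k\}\cap P_\rho|}{(k-k')^3(\rho-\rho')^p}
\end{multline*}
whenever $\frac12\le k'<k\le1$ and $1\le\rho'<\rho\le2$. There is
$c=c(N,p,\Gamma)>0$ such that $|\{v<1\}\cap P_2|\le c\,\Theta^{-N/p}$ implies
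$v\ge\frac12$ in $P_1$.
\end{lemma}
\begin{proof}
Put $\rho_n=1+2^{-n}$, $k_n=\rho_n/2$ and $Y_n=|\{v<k_n\}\cap P_{\rho_n}|$. Let
$\xi$ be a cutoff between $B_{\rho_{n+2}}$ and $B_{\rho_{n+1}}$. On each time
slice apply the inequality $\int|f|^p\le C|\{f\ne0\}|^{p/N}\int|Df|^p$ to
$f=(k_{n+1}-v)_+\xi$. This gives $Y_{n+2}\le C^{n+1}\Theta\,Y_n^{1+p/N}$.
Therefore $Y_{2n}\to0$ if $Y_0\le c\,\Theta^{-N/p}$.
\end{proof}

\subsection{Parabolic Capacity}\label{S:cap}
Let $F$ be a compact subset of a cylinder $U=B\times(t_1,t_2)$. Let $V$ be the
balayage of $a\mathbf 1_F$ for the scalar equation $v_t=\Delta_pv$. Then
$0\le V\le a$, the function $V$ lies in $L^p(t_1,t_2;W_o^{1,p}(B))$ and has zero
initial values, and $V_t-\Delta_pV$ is a non-negative measure supported in $F$.
The mass of this measure is $\cp_a(F,U)$; see \cite{KKKP,MS} and
\cite[Section 3]{AP}. Testing with $V$, regularized in time, gives
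\begin{equation}\label{energyV}
\iint_U|DV|^p\le a\,\cp_a(F,U).
\end{equation}
We use two theorems from \cite{AP}. Let $N\ge2$, $p>\frac{2N}{N+1}$, $p\ne2$,
and let $\Omega$ be bounded and open. Then (i) and (ii) of Theorem~\ref{T2} are
equivalent \cite[Theorem 1.2]{AP}. Moreover, the upper and lower Perron
solutions of $v_t=\Delta_pv$ coincide for each continuous datum on
$\partial\Omega$ \cite[Theorem 1.3]{AP}.

\section{Auxiliary Lemmas}\label{S:aux}
From now on the cylinders $Q_r(q)$ have their vertex at $(0,0)$. In
Sections~\ref{S:flat} and \ref{S:sharp} we assume that $u\in\cS_M(Q)$,
$K=K(Q)$, and $\sigma_K(e)\ge M/4$. Then
\begin{equation}\label{away}
h_e\ge M/8\quad\text{on }\BB .
\end{equation}

\subsection{Flat Caps}\label{S:flat}
\begin{lemma}\label{L:flat}
Let $l\le M/8$, $R\ge1$ and $d(e,l)\le Rl$. Put
$\theta=R^{-(p-2)_+}l^{2-p}\rho^p$, and suppose that
$P=B_{2\rho}\times(-2\theta,0]\subset Q$. There is $\nu>0$, depending only on
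the data, such that
\[
|\{h_e(u)<l\}\cap P|\le\nu R^{-\vartheta}|P|\quad\Longrightarrow\quad
h_e(u)\ge l/4\ \text{ in }B_\rho\times(-\theta,0].
\]
\end{lemma}
\begin{proof}
By scaling, $l=\rho=1$. Put $v=H(u)$, $X=|Dv|$, $Y=|Du|$, and
\[
\mathcal G=Y^{p-2}X^2+R^{-2}Y^p .
\]
Note that $X\le2Y$. We claim that, for all $\lambda\ge0$ and $\eps>0$,
\begin{equation}\label{young}
Y^{p-2}X\lambda\le\eps\mathcal G+C_\eps R^{(p-2)_+}\lambda^p,\qquad
X^p\le CR^{(2-p)_+}\mathcal G .
\end{equation}
For $p>2$ the second inequality is clear. The first follows from Cauchy's and
Young's inequalities, since
$Y^{p-2}\lambda^2=(R^{-2}Y^p)^{\frac{p-2}p}(R^{p-2}\lambda^p)^{\frac2p}$. For
$p<2$ both follow from
\[
Y^{p-2}X\le C(Y^{p-2}X^2)^{\frac{p-1}p},\qquad
X^p=(Y^{p-2}X^2)^{\frac p2}(Y^p)^{\frac{2-p}2}.
\]

For $k\le1$ the function $\vp=(k-H)_+^3$ vanishes on $\BB$, by \eqref{H2} and
\eqref{away}. Put $f=(k-v)_+\le1$. Then $|J_\vp|\le Cf^2Y^{p-2}X$, while
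\eqref{hess} and \eqref{H2} give $\cH_\vp\ge cf^2\mathcal G$. Test
\eqref{class} with $\eta^p$, where $\eta$ vanishes near the parabolic boundary
of $P$. Using \eqref{young} with $\lambda=|D\eta|/\eta$, we obtain
\begin{multline*}
\sup_t\int f^3\eta^p+R^{-(2-p)_+}\iint f^2|Dv|^p\eta^p\\
\le CR^{(p-2)_+}\iint f^2|D\eta|^p+C\iint f^3|\partial_t\eta^p| .
\end{multline*}
In the time variable $R^{(p-2)_+}t$, this gives the hypothesis of
Lemma~\ref{L:DG} with $\Theta=R^{|p-2|}$. Since $\{v<1\}\subset\{h_e(u)<1\}$,
we get $v\ge\frac12$ in the smaller cylinder. By \eqref{H1},
$h_e(u)\ge\frac14$ there.
\end{proof}

\subsection{A Class of Positive Functions}
When $R$ is bounded, $H(u)$ satisfies energy inequalities like those of a scalar
super-solution. Its flux need not be comparable with $|D[H(u)]|^{p-1}$, so the
weak Harnack inequality of \cite{Ku} does not apply. We prove a substitute from
the energy inequalities alone.

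Since $N(2-p)<p$, we can fix $\beta>N$ with $\beta(2-p)<p$. We then fix
$0<\gamma<\min\{1,p-1\}$ so small that
\begin{equation}\label{expo}
\beta(1-\gamma)>N,\qquad
\mu:=\max\{1,(1+\gamma)(p-1)\}<\mu':=p-1-\gamma+\frac p\beta .
\end{equation}
Let $W$ be bounded between two positive constants in a cylinder, and
left-continuous in time with values in $L^1$. Put $W_k=\min\{W,k\}$. We write
$W\in\cW$ if there is $G\in L^p$ with $|DW|\le2G$ such that
\begin{multline}\label{E}
\int W_k^{1-\gamma}\eta^p\,dx\Big|_{t_1}^{t_2}
-\iint W_k^{1-\gamma}\partial_t\eta^p\\
\ge\iint_{\{W<k\}}\Big(\frac1\Gamma\,G^pW^{-1-\gamma}\eta^p
-\Gamma\,W^{p-1-\gamma}|D\eta|^p\Big)
\end{multline}
for all $k>0$, all $t_1<t_2$, and all Lipschitz $\eta\ge0$ with compact support
in space. The double integrals are taken over $t_1<t<t_2$. The class is
invariant under intrinsic scaling and under the truncation $W\mapsto W_k$. In
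this subsection constants may also depend on $\Gamma$.

Inequality \eqref{E} is unchanged if $W_k^{1-\gamma}$ is replaced by
$W_k^{1-\gamma}-k^{1-\gamma}$ on the left. So Lemma~\ref{L:DG} applies with
$\Theta=1$. It yields $\nu_o>0$ such that, for
$P=B_{2\rho}\times(t-2k^{2-p}\rho^p,t]$,
\begin{equation}\label{DGW}
|\{W<k\}\cap P|\le\nu_o|P|\quad\Longrightarrow\quad
W(\cdot,t)\ge k/2\ \text{ in }B_\rho .
\end{equation}

\begin{lemma}\label{L:exp}
For each $\alpha>0$ there are $b,c_\alpha>0$ with the following property. If
$W\in\cW$ in $B_8\times[t,t+bk^{2-p}]$ and
$|\{W(\cdot,t)\ge k\}\cap B_5|\ge\alpha$, then
$W(\cdot,t+bk^{2-p})\ge c_\alpha k$ in $B_1$.
\end{lemma}
\begin{proof}
We may assume that the initial time is $0$ and the initial level is $1$.
Constants may depend on $\alpha$. Let $\eta$ be a cutoff between $B_5$ and
$B_6$. For $k\le1$, \eqref{E} gives
$\int W_k^{1-\gamma}\eta^p(\cdot,t)\ge\alpha k^{1-\gamma}-Ctk^{p-1-\gamma}$.
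Hence there is $\eps>0$ such that
\[
|\{W(\cdot,t)\ge\eps k\}\cap B_6|\ge\alpha/4
\qquad\text{for }k\le1,\quad0\le t\le\eps k^{2-p}.
\]
Define the decreasing function
\[
\lambda(t)=\eps(1+t/\eps)^{\frac1{2-p}}\ \text{ if }p>2,\qquad
\lambda(t)=\eps(1-t/b)^{\frac1{2-p}}\ \text{ if }p<2 .
\]
In the second case $t<b$, and $b\le\eps$ will be chosen below. In both cases
$\tau=\int_0^t\lambda^{p-2}$ ranges over $[0,\infty)$, and
$Z(x,\tau)=W(x,t)/\lambda(t)$ satisfies
\begin{equation}\label{Zmeas}
|\{Z(\cdot,\tau)\ge1\}\cap B_6|\ge\alpha/4 .
\end{equation}
Moreover $Z\in\cW$, with the same $\Gamma$. To see this, divide the time
interval into short pieces, and replace $\lambda$ on each piece by its value at
the right endpoint. On each piece \eqref{E} holds by scaling. At the junctions
the function $Z_k^{1-\gamma}$ jumps upwards, because $\lambda$ decreases. Now
add the inequalities and let the mesh tend to zero.

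Let $k_*=2^{-n}$, $\theta=2^{p+1}k_*^{2-p}$ and $T=\max\{2^{p+1},\theta\}$. For
$k_*\le k\le1$ we have $k^{2-p}\le T$, so \eqref{E} gives
\[
\int_0^T\!\!\int_{\{Z<k\}\cap B_6}|DZ|^p\le CTk^p .
\]
Let $A_j$ be the measure of $\{Z<2^{-j}\}$ in $B_6\times(0,T)$. By
\eqref{Zmeas}, De Giorgi's isoperimetric inequality and H\"older's inequality,
$A_{j+1}\le CT^{\frac1p}(A_j-A_{j+1})^{\frac{p-1}p}$ for $j<n$. Hence
$A_n\le Cn^{-\frac{p-1}p}T$. For a large $n$, independent of $b$, the
hypothesis of \eqref{DGW} with $k=k_*$ and $\rho=2$ therefore holds on some
subinterval of $(0,T]$ of length $\theta$. Let $t'$ correspond to its right
endpoint. Then
\[
W(\cdot,t')\ge k':=k_*\lambda(t')/2\quad\text{in }B_2,\qquad\tau(t')\le T.
\]
If $p>2$, then $\theta=T$, so $\tau(t')=T$, and we take $b=t'$.

If $p<2$, choose $b\le\nu_o(\eps k_*/2)^{2-p}$. Then
$b-t'=b(\lambda(t')/\eps)^{2-p}\le\nu_o(k')^{2-p}$. The function equal to
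$W_{k'}$ for $t>t'$ and to $k'$ for $t\le t'$ belongs to $\cW$ over $B_2$.
Applying \eqref{DGW} to it with $\rho=1$ gives $W(\cdot,b)\ge k'/2$ in $B_1$.
Finally, $\tau(t')\le T$ bounds $k'$ from below.
\end{proof}

\begin{lemma}\label{L:cold}
Let $W\in\cW$ in $B_3\times[0,2]$. Suppose that
\begin{equation}\label{cold}
|\{W(\cdot,t)>\rho^{-\beta}\}\cap B_\rho(y)|\le\tfrac12|B_\rho|
\end{equation}
for all $y\in B_2$, $t\in(0,2)$ and $\rho\le1$. Then
\[
\int_{B_1}W^{1-\gamma}(x,0)\,dx
+\int_0^1\!\!\int_{B_1}\big(G^{p-1}+W+W^{p-1}\big)\le C .
\]
\end{lemma}
\begin{proof}
For $1\le r\le2$ put $U_r=B_r\times(0,r)$ and
\[
I(r)=\int_{B_r}W^{1-\gamma}(x,0)\,dx+\iint_{U_r}G^pW^{-1-\gamma}<\infty .
\]
Let $1\le r<r+2d\le2$. Use \eqref{E} with $k>\sup W$ and a cutoff that vanishes
at the final time. This gives
\begin{equation}\label{c1}
I(r)\le Cd^{-p}\Big(1+\iint_{U_{r+d}}W^\mu\Big).
\end{equation}
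Let $k\ge d^{-\beta}$ and $\rho=k^{-1/\beta}$. By \eqref{cold} and Poincar\'e's
inequality for $\min\{(W-k)_+,k\}$, on a.e.\ time slice
\[
k^p|\{W\ge2k\}\cap B_\rho(y)|\le
C\rho^pk^{1+\gamma}\int_{B_\rho(y)}G^pW^{-1-\gamma}.
\]
Integrating in $t$ and in $y\in B_{r+d}$, we get
$|\{W\ge2k\}\cap U_{r+d}|\le Ck^{-\mu'}I(r+2d)$. Since $\mu<\mu'$, it follows
that
\begin{equation}\label{c2}
\iint_{U_{r+d}}W^\mu\le Ck^\mu+Ck^{\mu-\mu'}I(r+2d)
\qquad\text{for all }k\ge d^{-\beta}.
\end{equation}
Taking $k=Cd^{-C}$ with $C$ large, we find
$I(r)\le\frac12I(r+2d)+Cd^{-C}$. The usual iteration over radii gives
$I(\frac32)\le C$. Then \eqref{c2} bounds $\iint_{U_1}W^\mu$. To conclude, note
that $G^{p-1}\le G^pW^{-1-\gamma}+W^{(1+\gamma)(p-1)}$.
\end{proof}

\begin{proposition}\label{P:alt}
Let $W\in\cW$ in $B_8\times(-8,0]$, and put $S=B_2\times(-5,-\frac32)$. There
are constants $c_1,C>0$ such that either $W\ge c_1$ in
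$B_1\times(-\frac12,0]$, or
\begin{equation}\label{flux}
\iint_S\big(G^{p-1}+W+W^{p-1}\big)\le C .
\end{equation}
\end{proposition}
\begin{proof}
Let $\Lambda=1$ if $p<2$; for $p>2$ we choose $\Lambda\ge1$ at the end. In both
cases $\Lambda^{2-p}\le1$. Call $(y,t,\rho)$ a \emph{peak} if
$W(\cdot,t)>\Lambda\rho^{-\beta}$ on more than half of $B_\rho(y)$. The
intrinsic time of a peak is $T(\rho)=\Lambda^{2-p}\rho^{p-\beta(2-p)}$, and the
exponent of $\rho$ here is positive.

\emph{Step 1. A peak produces a wider one.} We claim that there is $A>2$,
independent of $\Lambda$, with the following property. If $(y,t,\rho)$ is a peak
and $B_{3A\rho}(y)\times[t,t+2T(A\rho)]$ lies in the domain of $W$, then there
is a peak $(y',t',\rho')$ with
\[
2\rho\le\rho'\le A\rho,\qquad|y'-y|<2A\rho,\qquad t<t'<t+2T(A\rho).
\]
Suppose not. Rescale around $(y,t)$ with radius $A\rho$ and level
$\Lambda(A\rho)^{-\beta}$, and truncate the rescaled function at $(A/2)^\beta$.
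The result satisfies \eqref{cold}: for radii above $2/A$ by assumption, and for
the other radii by the truncation. At time zero it equals $(A/2)^\beta$ on half
of $B_{1/A}$. Lemma~\ref{L:cold} gives $A^{\beta(1-\gamma)-N}\le C$, which is
false for large $A$ by \eqref{expo}.

\emph{Step 2. The alternative.} Choose $\rho_o\le\frac15$, independent of
$\Lambda$, so small that $\sum_{i\ge0}2T(2^{-i}\rho_o)\le\frac14$. Suppose
there is no peak with $y\in B_3$, $-6<t<-\frac54$ and $\rho\le\rho_o$. Then
Lemma~\ref{L:cold}, rescaled to radius $\rho_o$ and level
$\Lambda\rho_o^{-\beta}$, applies at every point of $\overline S$. A finite
covering gives \eqref{flux}.

If there is such a peak, we apply Step 1 as long as the radius is at most
$\rho_o/A$. The radii at least double each time, so the centre moves by at most
$4\rho_o$ and the time by at most $\frac14$. We arrive at a peak
$(y,t_*,\rho)$ with
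\[
\rho_o/A<\rho\le\rho_o,\qquad B_\rho(y)\subset B_4,\qquad-6<t_*<-1 .
\]
It remains to bound $W(\cdot,t)$ from below in $B_1$, for $t\in(-\frac12,0]$.

\emph{Step 3. The case $p>2$.} Let $b$ be given by Lemma~\ref{L:exp} for
$\alpha=\frac12|B_{\rho_o/A}|$, and put $\Lambda=1+(2b)^{\frac1{p-2}}$. The
level $k$ defined by $bk^{2-p}=t-t_*$ satisfies
$(b/6)^{\frac1{p-2}}\le k\le\Lambda$. Lemma~\ref{L:exp}, started at time $t_*$,
gives the bound.

\emph{Step 4. The case $p<2$.} Let $k=\rho^{-\beta}$ and $\eta=\xi^n$, where
$\xi$ is a cutoff between $B_4$ and $B_5$. Since $p-1-\gamma<1-\gamma$, for a
large fixed $n$ Young's inequality gives
$\Gamma W_k^{p-1-\gamma}|D\eta|^p\le W_k^{1-\gamma}\eta^p+C$. By \eqref{E}, the
function $f(s)=\int W_k^{1-\gamma}\eta^p(\cdot,s)$ satisfies $f'\ge-f-C$. Hence,
for $t_*\le s\le0$,
\[
f(s)\ge c\,\rho_o^{N-\beta(1-\gamma)}-C\ge2|B_5|,
\]
if $\rho_o$ was chosen small enough. As $W_k\le(A/\rho_o)^\beta$, we deduce that
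\[
|\{W(\cdot,s)\ge1\}\cap B_5|\ge\alpha:=(\rho_o/A)^\beta|B_5|
\qquad\text{for }-1\le s\le0 .
\]
Let $b$ correspond to this $\alpha$, and fix $k_o\le1$ with
$bk_o^{2-p}\le\frac12$. Lemma~\ref{L:exp}, started at time $t-bk_o^{2-p}$ with
level $k_o$, gives the bound.
\end{proof}

\subsection{Sharp Caps}\label{S:sharp}
Let $Q=Q_r(q)$ with $0<q\le M$, and put $s=q^{2-p}r^p$. Given
$\kappa_1\in(0,1)$, we call the pair $(r,q)$ \emph{effective} in either of the
following two situations.
\begin{itemize}
\item[(a)] The map $u$ comes from a solution in a cylinder over $E$ by
Lemma~\ref{L:class}, with $x_o=0$, and
$q\le\kappa_1M[\delta(r)]^{\frac1{p-1}}$.
\item[(b)] There are $t_o\in[-s/2,0]$, $a\le\kappa_1M$, and a compact set
$F\subset\overline B_r\times[t_o-4s,t_o-2s]$ such that $u=0$ near $F$ and
\eqref{test} holds with $x_o=0$.
\end{itemize}

\begin{lemma}\label{L:sharp}
For each $R\ge1$ there are $\kappa,\kappa_1\in(0,\frac18]$, depending only on
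$R$ and the data, with the following property. If $(r,q)$ is effective and
$d(e,\kappa q)\le R\kappa q$, then $h_e(u)\ge\kappa q$ in
$B_r\times(-s/2,0]$.
\end{lemma}
\begin{proof}
By scaling, $r=q=s=1$. Constants may depend on $R$, but not on $\kappa$ or
$\kappa_1$. Define $H$ by \eqref{defH} with $l=\kappa$. By \eqref{H1} and
\eqref{away}, $H\ge M_*:=M/64$ on $\BB$. Put
\[
W=\min\{H(u),M_*\},\qquad G=|Du|\,\mathbf 1_{\{H(u)<M_*\}} .
\]

\emph{Step 1. $W$ belongs to $\cW$.} It suffices to check \eqref{E} for
$k\le M_*$. Let $\chi$ be smooth and non-increasing, with $0\le\chi\le1$ and
$\chi=0$ on $[k,\infty)$. In \eqref{class} take
$\vp=\int_H^\infty\tau^{-\gamma}\chi(\tau)\,d\tau$, modified away from $K$ so as
to be smooth. By \eqref{H3} and \eqref{hess},
\[
\cH_\vp\ge c\,\chi(H)H^{-1-\gamma}|Du|^p,\qquad
|J_\vp|\le C\chi(H)H^{-\gamma}|Du|^{p-1}.
\]
Test with $\eta^p$, use Young's inequality, and let $\chi$ increase to
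$\mathbf 1_{(-\infty,k)}$. This gives \eqref{E}.

Take $\kappa=\min\{c_1/2,1/8\}$. If the first alternative of
Proposition~\ref{P:alt} holds, then $h_e(u)\ge c_1-\kappa/4\ge\kappa$ by
\eqref{H1}, and we are done. We therefore assume \eqref{flux}, and show that the
pair is not effective if $\kappa_1$ is small.

\emph{Step 2. A test function of small energy.} Fix an open set $S'\Subset S$
that contains $S''=\overline B_1\times[-\frac92,-2]$. Put
$\mathcal A=\{M_*/4\le H(u)\le M_*/2\}$. For $\vp=M_*^{-2}(M_*-H)_+^3$ we have,
by \eqref{H3},
\[
|\vp(u)-M_*|\le3W,\qquad|J_\vp|\le CG^{p-1},\qquad
\cH_\vp\ge cM^{-1}|Du|^p\mathbf 1_{\mathcal A}.
\]
Test \eqref{class} with a cutoff between $S'$ and $S$. By \eqref{flux},
\begin{equation}\label{shell}
\iint_{\mathcal A\cap S'}|Du|^p\le CM .
\end{equation}
Let $\zeta_o:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,\frac14]$ and to
$1$ on $[\frac12,\infty)$. Put $\zeta=\zeta_o(H/M_*)$ and $\Psi=\eta\,\zeta(u)$,
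where $\eta\in C_o^\infty(S')$ is a cutoff equal to $1$ near $S''$. We have
$\zeta(u)\le CW/M$, and by Lemma~\ref{L:H}
\[
|D\zeta(u)|\le CM^{-1}\mathbf 1_{\mathcal A},\qquad
|D^2\zeta(u)|\le CM^{-2}\mathbf 1_{\mathcal A},
\]
the derivatives being taken in $\R^m$. Inequality \eqref{class} for
$\vp=1-\zeta$ shows that $\Psi_t\ge\dvg X-f$, where
\[
X=\eta J_\zeta,\qquad
f=|\cH_\zeta|\,\eta+|J_\zeta||D\eta|+\zeta(u)|\eta_t| .
\]
From \eqref{flux}, \eqref{shell} and $\zeta^p\le\zeta^{p-1}$ we get, with
$p'=p/(p-1)$,
\begin{equation}\label{Psi}
\iint|D\Psi|^p\le CM^{1-p},\qquad\iint|X|^{p'}\le CM^{1-p'},\qquad
\iint f\le\frac CM .
\end{equation}

\emph{Step 3. The capacities.} In case (a), $(\eta-\Psi)(\cdot,t)$ belongs to
$W^{1,p}_o(E\cap B_2)$ for a.e.\ $t$. So for a.e.\ $t\in(-4,-2)$ the integral
$\int|D\Psi|^p\,dx$ is at least $\cp_p(\overline B_1\setminus E,B_2)$. By
\eqref{Psi},
\[
0<\delta(1)\le CM^{1-p}\le C\kappa_1^{p-1}\delta(1),
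\]
which is impossible for small $\kappa_1$.

In case (b), $\Psi=1$ near $F$, and $\Psi$ has compact support in the reference
cylinder of \eqref{test}. Let $V$ be the potential of $F$ and let $\mathcal C$
be its capacity. Test the equation of $V$ with a mollification of $\Psi$. Since
$0\le V\le a$, we obtain from \eqref{energyV} and \eqref{Psi}
\begin{align*}
\mathcal C&\le\|DV\|_p\|X\|_{p'}+a\|f\|_1+\|DV\|_p^{p-1}\|D\Psi\|_p\\
&\le C\big[(\kappa_1\mathcal C)^{1/p}+\kappa_1
+(\kappa_1\mathcal C)^{1/p'}\big].
\end{align*}
For small $\kappa_1$ this contradicts $\mathcal C>C_*$.
\end{proof}

\section{Proof of Theorems~\ref{T1} and \ref{T2}}\label{S:proof}
\subsection{The First Step}
Put $\eps=(1-\vartheta)/4$. We write $\lambda Q$ for the image of $Q$ under
$(x,t)\mapsto(\lambda x,\lambda t)$. The next proof fixes a number $R_*$ in
terms of the data. From then on, $\kappa$ and $\kappa_1$ are the constants of
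Lemma~\ref{L:sharp} for $R=R_*$.

\begin{lemma}\label{L:step}
Let $Q=Q_r(q)$ and $u\in\cS_M(Q)$. Suppose that $(r,q)$ is effective and
$\sup_Q|u|>M/2$. Then there is $R\ge1$ such that
\begin{equation}\label{drop}
w(K(Q))-w(K(\lambda Q))\ge c\,R^\eps q,\qquad\text{where }\lambda=cR^{-3p}<1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $K=K(Q)$. Since $K$ contains a point of norm greater than $M/2$, the set
$\Sigma=\{e:\sigma_K(e)\ge M/4\}$ has measure at least $c$. Put $l_o=\kappa q$.

Suppose first that $d(e,l_o)\le R_*l_o$ on at least half of $\Sigma$. For these
directions, Lemma~\ref{L:sharp} and \eqref{away} give
$\sigma_{K(Q/16)}(e)\le\sigma_K(e)-l_o$. The support function does not increase
in any direction, so \eqref{drop} holds with $R=1$.

Otherwise, since $\sum_k2^{-\eps k}<\infty$, there is $R=2^kR_*$ with $k\ge0$
such that
\[
\Sigma'=\{e\in\Sigma:\ Rl_o<d(e,l_o)\le2Rl_o\}\qquad\text{satisfies}\qquad
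\mathbf P(\Sigma')\ge cR^{-\eps}.
\]
Here $c$ does not depend on $R_*$. We raise the height of the caps to
$l=R^{2\eps}l_o$. By \eqref{mono},
\[
R^{1-2\eps}l\le d(e,l)\le2Rl\qquad\text{for }e\in\Sigma'.
\]
As $\operatorname{diam}K\le2M$, we have $l\le M/8$ if $R_*$ is large. Let $P$ be
the cylinder of Lemma~\ref{L:flat} for the parameters $l$, $2R$ and
$\rho=c'r/R$. Its half-height is
\[
\theta=(2R)^{-(p-2)_+}(\kappa R^{2\eps})^{2-p}(c'/R)^p\,q^{2-p}r^p .
\]
For a small $c'$, depending on $\kappa$, we have $P\subset Q$. Moreover
$B_\rho\times(-\theta,0]$ contains $\lambda Q$ with $\lambda=cR^{-3p}$.

By Fubini's theorem and Lemma~\ref{L:count}, applied with $y=u(x,t)$,
\[
\frac1{\mathbf P(\Sigma')}\int_{\Sigma'}
\frac{|\{h_e(u)<l\}\cap P|}{|P|}\,d\mathbf P(e)
\le CR^{3\eps-1}=CR^{-\eps}R^{-\vartheta},
\]
with $C$ independent of $R_*$ and $\kappa$. We fix $R_*$ so large that the
right-hand side is at most $\frac\nu2(2R)^{-\vartheta}$ for all $R\ge R_*$. Then
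Lemma~\ref{L:flat} applies to at least half of the directions in $\Sigma'$. For
these directions $\sigma_{K(\lambda Q)}(e)\le\sigma_K(e)-l/4$. So $w$ decreases
by at least $cR^{-\eps}l=c\kappa R^\eps q$.
\end{proof}

\subsection{The Induction}
\begin{proposition}\label{P:iter}
Let $q_0=q_J\in(0,M]$ and $0\le q_j\le q_0$ for $0<j<J$. Whenever $q_j>0$, let
$Q_j=Q_{r_j}(q_j)$ and $s_j=q_j^{2-p}r_j^p$. Assume that either
$r_j=2^{-j}r_0$ for all these $j$, or $s_j=2^{-j}s_0$ for all these $j$. Let
$u\in\cS_M(Q_0)$, and suppose that $(r_j,q_j)$ is effective whenever $0<j<J$,
$q_j>0$ and $Q_j\subset Q_0$. There is $C_2$, depending only on the data, such
that
\[
\sum_{0<j<J}q_j\ge C_2M\quad\Longrightarrow\quad|u|\le M/2\ \text{ in }Q_J .
\]
\end{proposition}
\begin{proof}
Let $\eps_1=\eps/(6p^2)$. Call an index $j$ \emph{good} if
$q_i\le2^{\eps_1|i-j|}q_j$ for all $i$. The indices $0$ and $J$ are good, and
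$q_j>0$ for every good $j$. Given $i$, an index $j$ that maximizes
$2^{-\eps_1|i-j|}q_j$ is good and satisfies $q_i\le2^{-\eps_1|i-j|}q_j$. Hence
\begin{equation}\label{good}
\sum_iq_i\le C\sum_{j\text{ good}}q_j .
\end{equation}
If $j<i$ are both good, then $(q_i/q_j)^{\pm(p-2)}\le2^{(i-j)/2}$. Under either
assumption on the scales, it follows that
\begin{equation}\label{nest}
Q_i\subset2^{-\frac{i-j}{2p}}Q_j .
\end{equation}

Suppose that $\sup_{Q_J}|u|>M/2$. By \eqref{nest}, Lemma~\ref{L:step} applies in
$Q_j$ for each good $j$ with $0<j<J$. Let $R$ and $\lambda$ be the numbers it
provides, and put $n=\lceil2p\log_2(1/\lambda)\rceil$. Then
$2^{\eps_1n}\le CR^\eps$, and therefore
\begin{equation}\label{pay}
\sum_{j\le i<j+n,\ i\le J}q_i\le CR^\eps q_j
\le C\big[w(K(Q_j))-w(K(\lambda Q_j))\big].
\end{equation}
By \eqref{nest}, $Q_i\subset\lambda Q_j$ for every good $i\ge j+n$.

Start from the first positive good index, and pass from $j$ to the first good
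index $i\ge j+n$. Stop when this index is $J$ or does not exist. The sums in
\eqref{pay} then cover all good indices between $0$ and $J$, and their
right-hand sides add up to at most $Cw(K(Q_0))\le CM$. With \eqref{good} and
$q_0=q_J\le M$, we get $\sum_iq_i\le CM$. It suffices to take $C_2$ larger than
this constant.
\end{proof}

\subsection{Cylindrical Domains}
\begin{proof}[Proof of Theorem~\ref{T1}]
Subtract $g(x_o,t_o)$ from $u$ and $g$, and translate $(x_o,t_o)$ to the origin.
Put $r_j=2^{-j}R_o$, $A_j=[\delta(r_j)]^{\frac1{p-1}}\le1$,
$M_n=2^{-n}\omega_o$ and $j_0=0$. Suppose that $j_n$ has been found such that
\begin{equation}\label{stage}
|u|\le M_n\quad\text{in }Q_{r_{j_n}}(M_n)\subset Q_{R_o}(\omega_o).
\end{equation}
If $M_n<16\omega_g$, we stop. Otherwise let $J$ be the first integer with
$\kappa_1\sum_{j_n<j<J}A_j\ge C_2$, and set $j_{n+1}=J+1$. If there is no such
$J$, set $j_{n+1}=\infty$ and stop. In both cases
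\[
\sum_{j_n\le j<j_{n+1}}A_j\le C .
\]
When $J$ exists, apply Lemma~\ref{L:class} and Proposition~\ref{P:iter} on the
indices $j_n,\dots,J$. We take $M=M_n$, $q_{j_n}=q_J=M_n$, and
$q_j=\kappa_1M_nA_j$ in between. This gives $|u|\le M_{n+1}$ in $Q_{r_J}(M_n)$.
That cylinder contains $Q_{r_{J+1}}(M_{n+1})$, so \eqref{stage} holds for $n+1$.

Now let $r_{i+1}<\rho\le r_i$, and let $n$ be the largest index constructed for
which $j_n+n\le i$. Then $Q_\rho(\omega_o)\subset Q_{r_{j_n}}(M_n)$, so
$|u|\le M_n$ in $Q_\rho(\omega_o)$. Either $M_n<16\omega_g$, or
$i\le j_{n+1}+n$. In the second case, since $\delta(s)\le C\delta(r_j)$ for
$r_{j+1}\le s\le r_j$,
\[
\int_\rho^{R_o}[\delta(s)]^{\frac1{p-1}}\frac{ds}s
\le C\sum_{j\le i}A_j\le C(n+1).
\]
Both cases give \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{C1} and \ref{C2}]
Take $\omega_o=1+\sup|u|+\sup|g|$. Apply \eqref{decay} at the points $(x_o,t)$
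with $t$ near $t_o$, choosing first $R_o$ and then $\rho$ small. This proves the
first part of Corollary~\ref{C1}. If the integral converges, then by the theorem
of Kilpel\"ainen and Mal\'y \cite{KM} there is a bounded $p$-harmonic function
$v$ in $E$, with smooth boundary datum in the Sobolev sense, that does not attain
this datum at $x_o$. The stationary map $(v,0,\dots,0)$ proves the second part.

Under the hypotheses of Corollary~\ref{C2}, the choice $R_o=\sqrt\rho$ in
\eqref{decay} gives $|u(x,t)-g(x_o,t)|\le C|x-x_o|^\alpha$ for some $C,\alpha>0$.
This holds uniformly for $x_o\in\partial E$ and $t$ bounded away from zero.
Combining it in the usual way with the interior estimates of
\cite[Chapters VIII--IX]{DB} gives the result.
\end{proof}

\subsection{Arbitrary Domains}
\begin{proof}[Proof of Theorem~\ref{T2}]
We know that (i) and (ii) are equivalent, and (iii) contains (iv).

\emph{(i) implies (iii).} We may assume that $g(z_o)=0$. Let $u_n$ be the
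approximating solutions; they are uniformly bounded. It suffices to prove the
following claim and iterate it. If $|u_n|\le M$ in a neighbourhood $U$ of $z_o$
for all large $n$, then $|u_n|\le M/2$ in a smaller neighbourhood, independent
of $n$, for all large $n$.

Shrink $U$ so that $|g_n|\le M/16$ in $U$ for large $n$. By
Lemma~\ref{L:class}, $\pi(u_n)$ belongs to $\cS_M$ in every cylinder contained
in $U$. Since $\Omega_n\Subset\Omega$, it vanishes near $U\setminus\Omega$. Let
$a=\kappa_1M$, and let $j_o$ be large. By (i), there are $J>j_o$ and numbers
$q_j\in[0,a]$ with
\[
\sum_{j_o<j<J}q_j\ge C_2M,
\]
such that each positive $q_j$ passes the test \eqref{test} with $s=2^{-j}$. Put
$q_{j_o}=q_J=a$. Place the vertex of the cylinders $Q_j$ at
$(x_o,t_o+2^{-J-1})$. If $j_o$ is large enough, then $Q_{j_o}\subset U$. The
intermediate pairs with $Q_j\subset Q_{j_o}$ are effective by (b).
Proposition~\ref{P:iter} gives $|u_n|\le M/2$ in $Q_J$. This cylinder is a
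neighbourhood of $z_o$ and does not depend on $n$.

\emph{(iv) implies (ii).} Let $f\in C(\partial\Omega)$ be real-valued. Extend it
to a continuous function with compact support, and approximate it uniformly by
bounded Lipschitz functions $f_n$. Exhaust $\Omega$ by stacks $\Omega_n$ built
from dyadic cubes, and let $v_n$ be the scalar solutions of $v_t=\Delta_pv$ in
$\Omega_n$ with data $f_n$. A subsequence converges locally uniformly in
$\Omega$ to a function $v$.

Let $\overline v$ belong to the upper Perron class of $f$, and let $\eta>0$. The
set $\{\overline v\le f-\eta\}$ is a compact subset of $\Omega$. For large $n$
it lies in the interior of $\Omega_n$, and $f_n\le\overline v+2\eta$ in the rest
of $\Omega$. The scalar comparison principle, applied slab by slab, gives
$v_n\le\overline v+2\eta$. Hence $v\le\overline v$. The lower class is treated
in the same way. By the resolutivity theorem quoted in Section~\ref{S:cap}, $v$
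is the Perron solution of $f$. Finally, $(v,0,\dots,0)$ is a generalized
solution of the prototype, so (iv) shows that $v$ tends to $f(z_o)$ at $z_o$.
\end{proof}

\end{document}
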